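\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\UU}[1]{\mathrm{U}(#1)}
\newcommand{\su}{\mathfrak{su}(2)}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}

\newtheorem{thm}{Theorem}
\newtheorem*{cor}{Corollary}
\newtheorem*{claima}{Claim}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{obs}[lemma]{Observation}

\begin{document}

\subjclass[2020]{Primary: 57K40, 57N35. Secondary: 57K10, 57N70, 57S17.}
\title{Tame Spines of $4$-Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct smooth compact $4$-manifolds, homotopy equivalent to $S^2$, that have no tame spine even in the topological category. The same examples give knots in homology spheres that are not topologically homology concordant to any knot in $S^3$. We also show that the least genus of a tame surface generating the homology of a topological $4$-manifold homotopy equivalent to $S^2$ can be arbitrarily large.
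\end{abstract}

\vspace{1cm}

If a compact manifold has the homotopy type of a closed manifold of lower dimension, one would like to find the second manifold inside the first. In codimension two this can be done in the simply connected case in all high dimensions, provided that the embedding is only required to be piecewise linear \cite{CS}.

Dimension four is different. Matsumoto \cite{Mat} found a $4$-manifold homotopy equivalent to the torus with no PL spine, and the corresponding question for $S^2$ became Problem 4.25 of \cite{Kirby}. Levine and Lidman \cite{LL} answered it with smooth $4$-manifolds, homotopy equivalent to $S^2$, that have no PL spine ({\it cf.} also \cite{HP}). In a similar vein, Levine \cite{Lev} found knots in the boundaries of contractible $4$-manifolds that are not smoothly homology concordant to knots in $S^3$ ({\it cf.} \cite{Ak}, \cite{HLL}, \cite{HSZ}). These results depend on smooth invariants.

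Topological surgery suggests that the topological category should behave better. Call a surface in a topological $4$-manifold {\it tame} if it is locally flat except at finitely many interior points, near each of which the pair is the cone on a smooth knot in $S^3$. A {\it tame spine} is a tame closed surface whose inclusion is a homotopy equivalence. Two questions arise.

\vspace{3mm}

\noindent{\bf Question 1.} {\it Does every compact $4$-manifold homotopy equivalent to $S^2$ have a tame spine?}

\vspace{3mm}

\noindent{\bf Question 2.} {\it Is every knot in a homology $3$-sphere concordant to a knot in $S^3$, by a locally flat annulus in some topological homology cobordism?}

\vspace{3mm}

The evidence for both has been positive. Kim and Ruberman \cite{KR} showed that infinitely many of the manifolds of \cite{LL} do have tame spines. C.~Davis \cite{Da} showed that the answer to Question 2 is yes modulo any given term of the Whitney tower filtration. We show that the answer to both questions is no.

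Manifolds below are compact, oriented and topological unless otherwise stated, and homology cobordisms are integral. A group has {\it weight one} if it is normally generated by one element. A sequence $(a_1,\dots,a_k)$ of pairwise coprime integers greater than $1$ is {\it admissible} if $k\geq 3$ and
$$
\frac1{a_1}+\dots+\frac1{a_{k-1}}\leq\frac12,\qquad 2a_k>a_i\ \text{ for all } i.
$$
The sequence $(4,5,3)$ is an example.

\begin{thm}\label{thm:A}
Let $Y$ be a connected sum of lens spaces whose orders form an admissible sequence with $a_1$ even. Then $Y$ is not topologically homology cobordant to any $3$-manifold whose fundamental group has weight one.
\end{thm}

Every surgery on a knot in $S^3$ has a fundamental group of weight one, and this leads to the promised examples.

\begin{cor}
Let $s$ be a positive odd integer and let $J$ be a regular fiber of the Brieskorn sphere $\Sigma(4,4s-1,4s+1)$.
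\begin{itemize}
\item[(a)] There is a smooth $4$-manifold homotopy equivalent to $S^2$, obtained from a contractible manifold by attaching a $2$-handle along $J$, which has no tame spine.
\item[(b)] The knot $J$ is not topologically homology concordant to any knot in $S^3$, and it bounds no tame disk in any topological homology $4$-ball.
\end{itemize}
\end{cor}

Our second theorem shows that the failure can be as large as one likes.

\begin{thm}\label{thm:B}
Let $W$ be a $4$-manifold homotopy equivalent to $S^2$ whose boundary is a connected sum of $k$ lens spaces of admissible orders. Then every connected tame closed surface representing a generator of $H_2(W)$ has genus at least $(k-2)/2$. Such manifolds $W$ exist for every $k\geq3$.
\end{thm}

Our argument bears some resemblance to the method of Chen, Kwasik and Schultz \cite{CKS}. They rule out hypothetical symmetries of $S^4$ by passing to a cyclic subgroup with isolated fixed points and using the Atiyah--Bott theorem \cite{AB}, according to which the tangent representations at such points constrain one another. No smooth structure on the $4$-manifold is needed. We also use isolated fixed points, but of a different group action. Our cyclic group has order two, and it acts on a space of $\UU2$ representations of the fundamental group of the $4$-manifold. A tame spine would produce an odd number of isolated fixed points, which the mod $2$ form of the fixed point formula \cite{CF} forbids.

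Several ideas are borrowed. For a product cobordism, our count is a mod $2$ variant of Howie's proof \cite{Ho} that a free product of three nontrivial cyclic groups does not have weight one. Counting reducible flat connections on {\it smooth} homology cobordisms is due to Fintushel and Stern \cite{FS}, Mati\'c \cite{Mc} and Ruberman \cite{Ru}. In place of their anti-self-duality equation we use a finite-dimensional equation that requires only Poincar\'e duality. It is modeled on the way Borisov and Joyce \cite{BJ} and Oh and Thomas \cite{OT} discard half of an obstruction space, and it uses the topological charge of a lattice gauge field ({\it cf.} \cite{Lu}).

Nothing is claimed here about wild embeddings. Our arguments also leave the following open.

\vspace{2mm}

\noindent{\bf Problem 1.} {\it Does the conclusion of Theorem 1 hold for every connected sum of three lens spaces, for instance when the orders are $2$, $3$ and $5$?}

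\vspace{2mm}

\noindent{\bf Problem 2.} {\it Is the least genus of a tame generating surface unbounded among smooth $4$-manifolds homotopy equivalent to $S^2$?}

\vspace{3mm}

There are two sections. Section 1 develops the fixed point argument and proves Theorem 1. Section 2 constructs the examples and proves the Corollary and Theorem 2.

\section{Homology cobordisms and fixed points on representation spaces}

\noindent{\it Proof of Theorem 1.} As motivation we first describe the product case, following \cite{Ho}. The $\UU2$ representations of $\ZZ_{a_1}*\dots*\ZZ_{a_k}$ that send the generators to given non-scalar conjugacy classes form a product of $k$ two-spheres. Conjugation by $\diag(1,-1)$ is an involution of this product with $2^k$ fixed points. If an element $\gamma$ is never sent to a scalar, its axis defines an equivariant map to $S^2$. Prescribing the axes of $\gamma$ and of the last generator then cuts out, after a perturbation, a closed manifold with an involution. For well chosen conjugacy classes this involution has an odd number of fixed points, which is impossible.

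For a general cobordism the representation space is singular, so we need the fixed point theorem of \cite{CF} in the following form.

\begin{lemma}\label{lem:CF}
Let $\tau$ be a smooth involution of a smooth, possibly noncompact, manifold $U$ without boundary. Let $s$ be a smooth equivariant section, with compact zero set, of a $\tau$-vector bundle $E\to U$. Suppose that at every zero $p$ fixed by $\tau$, the derivative $Ds:T_pU\to E_p$ is an isomorphism on the $(+1)$-eigenspaces, and $\dim T_pU>\dim E_p$. Then the number of fixed zeros is even.
\end{lemma}

\begin{proof}
The fixed zeros are isolated, hence finite in number. Near each of them, linearize the involutions on $U$ and $E$. Add to $s$ an invariant bump function times a small linear map between the $(-1)$-eigenspaces, chosen so that $Ds$ becomes onto. This does not change $s$ on $U^\tau$. The section is now transverse to zero near the fixed zeros. The remaining zeros lie in a compact subset of the free part of $U$, where a further small equivariant perturbation makes $s$ transverse.

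The zero set is now a closed manifold with an involution. Its fixed points are the original fixed zeros; they are isolated and lie on components of positive dimension. Consider the components of dimension $d>0$. Remove invariant disks around the fixed points and divide by $\tau$. The result has one boundary component $\RR P^{d-1}$ for each fixed point. If $w$ is the class of the double cover, then $w^{d-1}$ is nonzero on each boundary component and vanishes on their sum.
\end{proof}

Let $X$ be a connected $4$-manifold with nonempty boundary and let $\chi:\pi_1X\to\UU1$ be a character. In the rest of this section, the representations $\rho$ take values in $\UU2$ and have determinant $\chi$. We write $\ad\rho$ for the local system $\su$ with the inner product $\langle a,b\rangle=-\tr(ab)$. Assume that every component $Z$ of $\partial X$ is of one of two kinds, and define a set $\cB(Z)$ of representations of $\pi_1Z$ accordingly.

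\begin{itemize}
\item[(i)] $Z$ is a lens space on which $\chi$ is nontrivial, and $\cB(Z)$ is the conjugacy class of $\chi\oplus1$.
\item[(ii)] $Z$ is the product of a closed surface and a circle, and $\cB(Z)$ consists of the representations that send the circle factor to a non-scalar matrix.
\end{itemize}

In either case each $\rho\in\cB(Z)$ is conjugate to a sum $\rho_1\oplus\rho_2$ of characters. Thus $\ad\rho=\RR\oplus\CC_\psi$ with $\psi=\rho_1\rho_2^{-1}$, and $H^*(Z;\CC_\psi)=0$. Consequently
\begin{equation}\label{eq:bdry}
\dim H^0(Z;\ad\rho)=1,\qquad \dim H^1(Z;\ad\rho)=b_1(Z),
\end{equation}
and the space $Z^1(\pi_1Z;\ad\rho)$ of cocycles has dimension $2+b_1(Z)$. Varying the first eigenline and the character $\rho_1$ gives local coordinates on $\cB(Z)$, and there are $2+b_1(Z)$ of them. So $\cB(Z)$ is a smooth manifold whose tangent space is the space of cocycles.

Let $R$ be the space of representations of $\pi_1X$ that restrict to an element of $\cB(Z)$ for every $Z$. For a diagonal representation $\rho=\rho_1\oplus\rho_2\in R$ the character $\psi=\rho_1\rho_2^{-1}$ is nontrivial, and we put
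$$
\iota(\rho)=1+\dim_\CC H^1(X;\CC_\psi)-b^+(X;\psi).
$$
Here $b^+(X;\psi)$ is the positive index of the Hermitian cup product form on $H^2(X,\partial X;\CC_\psi)$. Given $\gamma\in\pi_1X$ and a square root $\zeta$ of $\chi(\gamma)$, call a diagonal $\rho$ {\it positive for} $(\gamma,\zeta)$ if
$$
\rho(\gamma)=\zeta\diag(e^{i\varphi},e^{-i\varphi})\quad\text{with}\quad\sin\varphi>0.
$$

\begin{prop}\label{prop:parity}
Suppose that $b_1(X)=b^+(X)=0$ and that $R$ is compact. Let $\gamma_1,\dots,\gamma_m\in\pi_1X$ be such that $\rho(\gamma_j)$ is non-scalar for all $\rho\in R$ and all $j$, and choose $\zeta_j$ with $\zeta_j^2=\chi(\gamma_j)$. If $\iota(\rho)>m$ for every diagonal $\rho\in R$, then the number of diagonal $\rho\in R$ that are positive for all the pairs $(\gamma_j,\zeta_j)$ is even.
\end{prop}

The proof has two stages. In Stage 1 we exhibit $R$ as the zero set of a section of a vector bundle of suitable rank. In Stage 2 we examine the fixed points.

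\vspace{2mm}

\noindent{\it Stage 1.} The pair $(X,\partial X)$ is homotopy equivalent to a finite simplicial pair $(M,M_0)$ ({\it cf.} \cite{We}). Order the vertices, and let $z=\sum z_\sigma\sigma$ be a relative $4$-cycle representing the fundamental class. Choose a maximal tree in $M$ that contains a maximal tree in each component of $M_0$. Represent $\chi$ by a $\UU1$-valued cocycle $(\chi_{ij})$ equal to $1$ on the tree.

A {\it field} $x$ assigns to each oriented edge a matrix $x_{ij}\in\UU2$, with $x_{ji}=x_{ij}^{-1}$, $\det x_{ij}=\chi_{ij}$, and $x_{ij}=1$ on the tree. We also put $x_{ii}=1$. A field is {\it flat} on a subcomplex if $x_{ij}x_{jl}x_{li}=1$ for all triangles of that subcomplex. Let $\cA$ be the space of fields that are flat on $M_0$ and have holonomy in $\cB(Z)$ on each component. It is a smooth manifold, namely the product of the $\cB(Z)$ and some $3$-spheres. The group $\UU2$ acts on it by conjugation, and $R$ is the set of flat fields in $\cA$. Everything constructed below is equivariant.

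Let $C^p$ be the Euclidean space of $\su$-valued functions on the $p$-simplices of $M$ that vanish on $M_0$. For $x\in\cA$ define $d_x:C^p\to C^{p+1}$ by
$$
(d_xc)_{i_0\dots i_{p+1}}=\Ad(x_{i_0i_1})\,c_{i_1\dots i_{p+1}}+\sum_{r\geq1}(-1)^rc_{i_0\dots\widehat{i_r}\dots i_{p+1}}.
$$
When $x\in R$ corresponds to $\rho$, this is a complex which computes $H^*(X,\partial X;\ad\rho)$. For $x$ near $R$ define the {\it curvature} $F(x)\in C^2$ by
$$
F(x)_{ijl}=\log(x_{ij}x_{jl}x_{li}),\qquad i<j<l.
$$
Write variations of $x$ as $e^{a_{ij}}x_{ij}$ for $i<j$. At $x\in R$, the tangent space $T_x\cA$ consists of the $1$-cochains $a$ on $M$ that vanish on the tree and are cocycles on $M_0$. The derivative of $F$ there is $a\mapsto d_xa$.

Let $\sigma$ be a $4$-simplex, with vertices renamed $0<\dots<4$ and barycentric coordinates $\lambda_0,\dots,\lambda_4$. For $c\in C^2$ put
$$
\omega_\sigma(c)=2\sum_{0<i<j}c_{0ij}\,d\lambda_i\wedge d\lambda_j,\qquad
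q(c)=\sum_\sigma z_\sigma\int_\sigma\langle\omega_\sigma(c)\wedge\omega_\sigma(c)\rangle.
$$
Suppose that $x\in R$ and $d_xc=0$. Trivialize $\ad\rho$ over $\sigma$ from the vertex $0$. Then $\omega_\sigma(c)$ is the constant $2$-form whose integrals over the triangles of $\sigma$ are given by $c$; that is, it is the Whitney form of $c$. By the simplicial de Rham theorem, $q(c)$ is the cup square of $[c]\in H^2(X,\partial X;\ad\rho)$ evaluated on $[X]$.

The next lemma is a discrete version of the Bianchi identity and the Chern--Weil formula.

\begin{lemma}\label{lem:CW}
There is a constant $C$ such that, for all $x$ in a neighborhood of $R$ in $\cA$,
$$
|d_xF(x)|\leq C|F(x)|^2\qquad\text{and}\qquad |q(F(x))|\leq C|F(x)|^3.
$$
\end{lemma}

\begin{proof}
Write $F=F(x)$. On a tetrahedron with vertices $0<1<2<3$,
$$
\Ad(x_{01})F_{123}=\log\big(e^{F_{012}}e^{F_{023}}e^{-F_{013}}\big)=F_{012}+F_{023}-F_{013}+O(|F|^2).
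$$
This is the first inequality.

For the second, let $\sigma$ be any simplex and consider the block matrix
$$
P_\sigma=(x_{ij}\lambda_j)_{i,j\in\sigma}
$$
as a function of $x$ and of a point of $\sigma$. If $x$ is flat on $\sigma$, then $P_\sigma=uv$, where $u$ is the column $(x_{i0})$, $v$ is the row $(x_{0j}\lambda_j)$, and $vu=1$. In this case $P_\sigma$ is idempotent. For $x$ near $R$ let $\Pi_\sigma$ be the spectral projection of $P_\sigma$ for the eigenvalues near $1$. It depends smoothly on both variables, and
$$
\alpha_\sigma=\tr\big(\Pi_\sigma(d\Pi_\sigma)^4\big)
$$
is a closed $4$-form in both variables. Recall that if an idempotent is written locally as $uv$ with $vu=1$, then this form equals $\tr(\Omega\wedge\Omega)$, where $\Omega$ is the curvature of the connection form $v\,du$.

On a face $\sigma'$ of $\sigma$, the columns of $P_\sigma$ with $j\notin\sigma'$ vanish. Thus $\Pi_\sigma$ is block triangular there, with diagonal blocks $\Pi_{\sigma'}$ and $0$, and $\alpha_\sigma$ restricts to $\alpha_{\sigma'}$. Put $I(x)=\sum z_\sigma\int_\sigma\alpha_\sigma$.

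If $x\in R$, then $u$ is constant on each simplex, so $I(x)=0$. Let $x_t$ be a smooth path in $\cA$ near $R$. By Stokes' theorem, $I(x_1)-I(x_0)$ is, up to sign, the integral of $\alpha$ over $\partial z\times[0,1]$. But $\partial z$ lies in $M_0$, where $x_t$ is flat. There $u$ depends only on $t$, so $\Omega$ is a multiple of $dt$ and $\alpha=0$. Hence $I$ is locally constant, and it vanishes on a neighborhood of $R$.

It remains to expand $\alpha_\sigma$ for a $4$-simplex $\sigma$ and fixed $x$. Conjugating $P_\sigma$ by the constant matrix $\diag(x_{0i})$ does not change $\alpha_\sigma$. It replaces $x_{ij}$ by $e^{\epsilon_{ij}}$, where $\epsilon_{ij}=-\epsilon_{ji}$, $\epsilon_{0j}=0$, and $\epsilon_{ij}=F_{0ij}$ for $0<i<j$. Now
$$
P_\sigma=P_0+P_1+O(|\epsilon|^2),\qquad P_0=u_0v_0,\qquad P_1=(\epsilon_{ij}\lambda_j),
$$
where $u_0$ is a column of identity matrices and $v_0=(\lambda_j)$. The term of first order in $\Pi_\sigma$ is $(1-P_0)P_1P_0+P_0P_1(1-P_0)$. By antisymmetry, $v_0P_1u_0=\sum\lambda_i\lambda_j\epsilon_{ij}=0$. Therefore $\Pi_\sigma=uv$ with $vu=1$, where
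$$
u=\Pi_\sigma u_0=u_0+P_1u_0+O(|\epsilon|^2),\qquad v=(v_0\Pi_\sigma u_0)^{-1}v_0\Pi_\sigma=v_0+O(|\epsilon|).
$$
The same bounds hold for derivatives along $\sigma$. It follows that
$$
v\,du=\sum_{i,j}\epsilon_{ij}\lambda_i\,d\lambda_j+O(|\epsilon|^2),\qquad \Omega=\omega_\sigma(F)+O(|F|^2).
$$
Thus $0=I(x)=-q(F)+O(|F|^3)$.
\end{proof}

For $x\in\cA$ define a quadratic form on $C^2\oplus C^3$ by
$$
\Phi_x(c,\eta)=q(c)+2\langle d_xc,\eta\rangle.
$$
For $x\in R$ let $Z^2=\ker d_x\subset C^2$ and $B^3=d_xC^2\subset C^3$. We can write
$$
Z^2=Z^2_0\oplus H^+\oplus H^-,
$$
invariantly under the stabilizer of $x$, where $Z^2_0$ is the radical of $q|Z^2$ and $q$ is positive definite on $H^+$ and negative definite on $H^-$. By Poincar\'e duality, $Z^2_0$ consists of the relative cocycles that are coboundaries on $M$. Any $1$-cochain on $M$ can be changed by a coboundary so as to vanish on the tree. Hence there is an exact sequence
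\begin{equation}\label{eq:tangent}
0\to Z^1(\pi_1X;\ad\rho)\to T_x\cA\xrightarrow{\ d_x\ }Z^2_0\to0.
\end{equation}

The subspace $B^3$ is isotropic for $\Phi_x$ and pairs perfectly with $C^2/Z^2$, and its orthogonal complement in $C^3$ lies in the radical of $\Phi_x$. Therefore
\begin{equation}\label{eq:split}
\Phi_x\ \cong\ (q|Z^2)\ \oplus\ (\text{the hyperbolic form on } B^3\oplus B^{3*})\ \oplus\ (\text{a zero form}),
\end{equation}
again equivariantly. The individual summands may jump with $x$, but the following holds.

\begin{lemma}\label{lem:rank}
The rank of $\Phi_x$ is the same for all $x\in R$.
\end{lemma}

\begin{proof}
Let $h^p$ and $\bar h^p$ be the dimensions of $H^p(X;\ad\rho)$ and $H^p(X,\partial X;\ad\rho)$. Let $r$ be the dimension of the kernel of $H^2(X,\partial X;\ad\rho)\to H^2(X;\ad\rho)$. Write $\equiv$ for equality up to a constant independent of $x$.

Since $\bar h^0=0$, we have $\dim B^3\equiv\bar h^1-\bar h^2$. Duality gives $\bar h^3=h^1$ and $\bar h^4=h^0$, so the Euler characteristic gives $h^0-h^1\equiv\bar h^1-\bar h^2$. The exact sequence of the pair, together with \eqref{eq:bdry}, gives
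$$
r\equiv h^0-h^1+\bar h^1\equiv2\bar h^1-\bar h^2.
$$
By \eqref{eq:split}, the rank of $\Phi_x$ is $\bar h^2-r+2\dim B^3\equiv0$.
\end{proof}

Regard $\Phi_x$ as a self-adjoint operator. By Lemma \ref{lem:rank} and the compactness of $R$, there is a $\delta>0$ such that for $x\in R$ all its nonzero eigenvalues have absolute value at least $2\delta$. On an invariant open neighborhood $V$ of $R$ the number $-\delta$ is not an eigenvalue. The eigenvectors with eigenvalue less than $-\delta$ then span a smooth subbundle $E^-$ of $V\times(C^2\oplus C^3)$. Let $E$ be the quotient bundle, pulled back to $U=V\times C^3$, and define a section of $E$ by
$$
s(x,\eta)=(F(x),\eta)\bmod E^-_x.
$$

\begin{lemma}\label{lem:chart}
If $V$ is small enough, then $s^{-1}(0)=R\times\{0\}$. At a zero $(x,0)$ corresponding to $\rho$, the kernel and cokernel of $Ds$ are isomorphic to $Z^1(\pi_1X;\ad\rho)$ and $H^+$ respectively, as representations of the stabilizer of $x$.
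\end{lemma}

\begin{proof}
Suppose that $s(x,\eta)=0$, and write $F=F(x)$. The definition of $E^-$ and Lemma \ref{lem:CW} give
$$
\delta(|F|^2+|\eta|^2)\leq-\Phi_x(F,\eta)\leq C|F|^3+2C|F|^2|\eta|\leq2C|F|\,(|F|^2+|\eta|^2).
$$
Shrink $V$ so that $2C|F|<\delta$ on $V$. Then $F=0$ and $\eta=0$, which proves the first assertion.

The derivative sends $(a,\eta)$ to $(d_xa,\eta)$ modulo $E^-_x$. Since $d_xa\in Z^2_0$, we have $\Phi_x(d_xa,\eta)=0$. So $(d_xa,\eta)$ lies in $E^-_x$ only if it is zero, and \eqref{eq:tangent} identifies the kernel. By \eqref{eq:split}, $E^-_x\cong H^-\oplus B^3$. As $C^2\cong Z^2\oplus B^3$, it follows that
$$
E_x\cong Z^2_0\oplus H^+\oplus C^3.
$$
On the other hand, the tangent space of $U$ is isomorphic to $Z^1(\pi_1X;\ad\rho)\oplus Z^2_0\oplus C^3$. Comparing the two identifies the cokernel.
\end{proof}

\noindent{\it Stage 2.} We now bring in the involution $\tau$ given by conjugation with $\diag(1,-1)$.

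\begin{proof}[Proof of Proposition \ref{prop:parity}]
The points of $R$ fixed by $\tau$ are the diagonal representations. At such a point, $\tau$ acts on $\ad\rho=\RR\oplus\CC_\psi$ by $+1$ on $\RR$ and by $-1$ on $\CC_\psi$. Apply Lemma \ref{lem:chart}. On the $(+1)$-eigenspaces, the kernel and cokernel of $Ds$ have dimensions $b_1(X)=0$ and $b^+(X)=0$. Since $\psi\neq1$, the space $Z^1(\pi_1X;\CC_\psi)$ has complex dimension $1+\dim_\CC H^1(X;\CC_\psi)$. Hence the real index of $Ds$ is $2\iota(\rho)$.

Represent $\gamma_j$ by an edge loop, and shrink $V$ so that the holonomy of every $x\in V$ around this loop is non-scalar. Divide the holonomy by $\zeta_j$, take the traceless part, and normalize it. This defines a smooth equivariant map $f_j$ from $U$ to the unit sphere of $\su$. The involution $\tau$ fixes two poles of this sphere. A diagonal $\rho$ is positive for $(\gamma_j,\zeta_j)$ exactly when $f_j$ sends it to the pole in the direction of $\diag(i,-i)$, which we call north.

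Restrict to the open subset of $U$ on which no $f_j$ is the south pole. In stereographic coordinates centered at the north pole, $f_j$ becomes an equivariant map to $\RR^2$, with $\tau$ acting by $-1$. The section $(s,f_1,\dots,f_m)$ of $E\oplus\RR^{2m}$ has compact zero set, and its fixed zeros are the representations to be counted. At each of them the derivative is still an isomorphism on the $(+1)$-eigenspaces, and its index is $2\iota(\rho)-2m>0$. Lemma \ref{lem:CF} completes the proof.
\end{proof}

To use the proposition we need an odd count, and this is the purpose of admissibility.

\begin{obs}\label{obs:angles}
Let $(a_1,\dots,a_k)$ be admissible, and put $\theta_i=\pi/a_i$ for $i<k$. There is a multiple $\theta_k\in(0,\pi)$ of $\pi/a_k$ such that exactly $2^{k-1}-1$ of the sign vectors $\varepsilon\in\{\pm1\}^k$ with $\varepsilon_k=1$ satisfy $\sin(\sum\varepsilon_i\theta_i)>0$.
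\end{obs}

\begin{proof}
Let $\Theta\leq\pi/2$ be the sum of $\theta_1,\dots,\theta_{k-1}$, and let $\theta$ be the least of them. The open interval $(\Theta-2\theta,\Theta)$ lies in $(0,\pi/2)$ and has length greater than $\pi/a_k$. Choose $\theta_k$ in this interval. If $\varepsilon_k=1$ and all the other signs are negative, then $\sum\varepsilon_i\theta_i=\theta_k-\Theta$ lies in $(-\pi,0)$. For every other $\varepsilon$ with $\varepsilon_k=1$, the sum lies between $\theta_k-\Theta+2\theta>0$ and $\theta_k+\Theta<\pi$.
\end{proof}

We have no control over the representations of the far end of a homology cobordism, so we remove that end by doubling. The next statement is general enough to serve in Section 2 as well. We write $e(X)$ for the Euler characteristic.

\begin{prop}\label{prop:double}
Let $X$ be the double of a connected $4$-manifold $X_1$ along a connected $3$-dimensional submanifold of $\partial X_1$, and let $\gamma\in\pi_1X$. Assume the following.
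\begin{itemize}
\item[(a)] $\partial X$ consists of lens spaces $L_1,\dots,L_k\subset\partial X_1$ of admissible orders $a_1,\dots,a_k$, their mirror images, and possibly one component of kind (ii) whose circle factor represents $\gamma$.
\item[(b)] The map $\bigoplus H_1(L_i)\to H_1(X_1)$ and the folding map $H_1(X)\to H_1(X_1)$ are isomorphisms, and $\gamma$ generates $H_1(X)$.
\item[(c)] $b^+(X)=0$ and $e(X)\leq-4$.
\end{itemize}
Then there is a homomorphism $\rho:\pi_1X\to\UU2$ such that $\rho(\gamma)$ is scalar, $\rho$ is not scalar on $\pi_1L_1$, and $\det\rho$ is injective on $\pi_1L_1$.
\end{prop}

\begin{proof}
Take the angles of Observation \ref{obs:angles}. The group $H_1(X)$ is cyclic of order $a_1\cdots a_k$, so there are characters $\chi_j$ with $\chi_j(\gamma)=e^{2i\theta_j}$. The character $\chi_j$ is nontrivial on $L_j$ and its mirror image, and trivial on the other lens spaces. Moreover, $\chi_1$ is injective on $\pi_1L_1$. Put $\chi=\chi_1\cdots\chi_k$.

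Consider the compact set of representations of determinant $\chi$ that are conjugate to $\chi\oplus1$ on each of the $2k$ lens spaces. It suffices to show that one of them is scalar on $\gamma$. Suppose not. Then the condition on a boundary component of kind (ii) holds automatically, so this compact set is $R$.

The diagonal elements of $R$ are the $2^k$ representations
$$
\rho_\varepsilon=\prod_{\varepsilon_j=1}\chi_j\ \oplus\prod_{\varepsilon_j=-1}\chi_j,\qquad\varepsilon\in\{\pm1\}^k.
$$
The corresponding character $\psi=\prod\chi_j^{\varepsilon_j}$ is nontrivial on each lens space and on $\gamma$, so $H^*(\partial X;\CC_\psi)=0$. Put $h=\dim_\CC H^1(X;\CC_\psi)$. By duality the cohomology of $X$ with coefficients in $\CC_\psi$ vanishes in degrees $0$ and $4$ and has dimension $h$ in degree $3$. In degree $2$ it has dimension $2h+e(X)$, and the cup product form is nonsingular. By (b), $\psi$ is pulled back under the folding map. Hence the reflection of $X$ preserves $\CC_\psi$ and reverses orientation, so the signature of this form is zero. Therefore
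$$
b^+(X;\psi)=h+\tfrac12e(X),\qquad \iota(\rho_\varepsilon)=1-\tfrac12e(X)\geq3.
$$

Apply Proposition \ref{prop:parity} with $m=2$. Take $\gamma_1=\gamma$ and $\zeta_1=\exp(i\sum\theta_j)$. Then $\rho_\varepsilon$ is positive for $(\gamma_1,\zeta_1)$ exactly when $\sin(\sum\varepsilon_j\theta_j)>0$. Take for $\gamma_2$ a generator of $\pi_1L_k$. The matrix $\rho_\varepsilon(\gamma_2)$ is $\diag(\chi(\gamma_2),1)$ or $\diag(1,\chi(\gamma_2))$ according to the sign of $\varepsilon_k$. So we can choose $\zeta_2$ such that positivity means $\varepsilon_k=1$. The proposition now says that $2^{k-1}-1$ is even, a contradiction.
\end{proof}

We can now finish the proof of Theorem 1. Suppose that $W_1$ is a homology cobordism from $Y=L_1\#\cdots\#L_k$ to $Y'$, and that $\gamma$ normally generates $\pi_1Y'$. Attach $k-1$ three-handles to $W_1$ along the connected sum spheres of $Y$. The result $X_1$ has boundary $Y'\sqcup L_1\sqcup\dots\sqcup L_k$. Let $X$ be its double along $Y'$.

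The handles do not change the fundamental group, so the Mayer--Vietoris sequence gives (b). It also gives $b_2(X)=0$, and $e(X)=-2(k-1)\leq-4$. Let $\rho$ be the representation provided by Proposition \ref{prop:double}. Since $\rho(\gamma)$ is scalar, $\rho$ is scalar on all of $\pi_1Y'$. Thus $\det\rho$ is the square of a character on $H_1(Y')\cong H_1(X)$, and hence also on $H_1(L_1)$. But the square of a character of a cyclic group of even order is not injective. This contradiction proves Theorem 1. \qed

\section{Tame surfaces in $4$-manifolds: spines and genus}

We begin with the structure of a tame surface, which is standard. The only deep ingredient is that a properly embedded locally flat surface in a $4$-manifold has a normal bundle, extending a given one on the boundary \cite[Section 9.3]{FQ}.

\begin{obs}\label{obs:nbhd}
A connected, oriented, tame closed surface $S$ in the interior of a $4$-manifold has a neighborhood
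$$
N=B\cup(S^\circ\times D^2).
$$
Here $B$ is a $4$-ball that meets $S$ in a disk, $K=S\cap\partial B$ is a knot, $S^\circ=S\setminus\operatorname{int}B$ is locally flat, and $S^\circ\times D^2$ is attached along a tubular neighborhood of $K$. In particular, $N\simeq S$. If $S$ is a sphere, then $\partial N$ is a surgery on $K$.
\end{obs}

\begin{proof}
Remove disjoint cone neighborhoods of the singular points, using one standard ball if there are none, and take a normal bundle of the rest of $S$. Join the balls in a tree pattern by narrow disjoint bands in $S$. Their union with the normal disk bundle over the bands is a boundary connected sum of balls, and this is $B$. The normal bundle over $S^\circ$ is trivial because $S^\circ$ has nonempty boundary.
\end{proof}

The same argument gathers the singular points of a tame disk into a single interior ball.

\vspace{2mm}

\noindent{\it Construction of the examples.} Let $(a_1,\dots,a_k)$ be admissible. Such sequences exist for every $k\geq3$: take an increasing sequence of sufficiently large primes. Let $\Sigma=\Sigma(a_1,\dots,a_k)$ be the Seifert fibered homology sphere, and let $J$ be a regular fiber. A nearby fiber defines a framing of $J$. Surgery with this framing gives a connected sum $Y$ of lens spaces of orders $a_1,\dots,a_k$ \cite{He}.

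By Freedman's theorem \cite{F}, $\Sigma$ bounds a contractible topological $4$-manifold $\Delta$. Attaching a $2$-handle to $\Delta$ along the framed knot $J$ gives a manifold
$$
W=\Delta\cup_J(D^2\times D^2),\qquad W\simeq S^2,\qquad\partial W=Y.
$$
This proves the existence statement in Theorem 2.

For $s$ odd, the sequence $(4,4s+1,4s-1)$ is admissible and its first term is even. Casson and Harer \cite{CH} showed that $\Sigma(p,ps-1,ps+1)$ bounds a smooth contractible manifold when $p$ is even and $s$ is odd. So in this case we may take $\Delta$ and $W$ to be smooth.

\begin{proof}[Proof of the Corollary]
(a) Suppose that this smooth $W$ has a tame spine, and let $N$ be the neighborhood of Observation \ref{obs:nbhd}. Then $H_*(W,N)=0$. By excision and duality, $W\setminus\operatorname{int}N$ is a homology cobordism from $Y$ to $\partial N$. The latter is a surgery on a knot in $S^3$, so its fundamental group is normally generated by a meridian. This contradicts Theorem 1.

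(b) Suppose that a locally flat annulus in a homology cobordism joins $J$ to a knot $K\subset S^3$. It has a neighborhood $S^1\times D^2\times[0,1]$ extending the framing of $J$. Performing the surgery at every level gives a homology cobordism from $Y$ to a surgery on $K$, again contradicting Theorem 1. If $J$ bounded a tame disk in a homology ball, we would obtain such an annulus by deleting a ball containing the singular points.
\end{proof}

For a surface of positive genus, the exterior is no longer a homology cobordism, and doubling it along the whole of $\partial N$ would make $b^+$ positive. We therefore double only along the knot exterior. This is why boundary components of kind (ii) were allowed in Section 1.

\vspace{2mm}

\noindent{\it Proof of Theorem 2.} Let $\partial W=L_1\#\cdots\#L_k$, and let $S$ be a connected tame surface of genus $g$ representing a generator of $H_2(W)$. Then $S\cdot S=\pm n$, where $n=|H_1(\partial W)|=a_1\cdots a_k$. Take $N$, $B$, $K$ and $S^\circ$ as in Observation \ref{obs:nbhd}, and put $W_1=W\setminus\operatorname{int}N$. We have
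$$
\partial N=E_K\cup(S^\circ\times S^1),
$$
where $E_K$ is the exterior of $K$ in $\partial B$. Let $\mu\in\pi_1E_K$ be a meridian.

Form $X_1$ from $W_1$ by attaching $k-1$ three-handles along the connected sum spheres of $\partial W$, and let $X$ be the double of $X_1$ along $E_K$. The boundary of $X$ consists of the $L_i$, their mirror images, and $\widehat S\times S^1$, where $\widehat S$ is the double of $S^\circ$. The circle factor represents $\mu$. So hypothesis (a) of Proposition \ref{prop:double} holds with $\gamma=\mu$.

\begin{claima}
The element $\mu$ normally generates $\pi_1X$, and hypothesis {\rm(b)} of Proposition \ref{prop:double} holds. Moreover, $b^+(X)=0$ and $e(X)=4g-2k+2$.
\end{claima}

We first deduce the theorem. If $2g\leq k-3$, then $e(X)\leq-4$. Proposition \ref{prop:double} then gives a representation that is scalar on $\mu$ but not on $\pi_1L_1$. This is impossible, since $\mu$ normally generates $\pi_1X$. Hence $2g\geq k-2$.

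\begin{proof}[Proof of Claim]
The map $\pi_1\partial N\to\pi_1N$ is onto, and its kernel is the normal closure of $\mu$. Since $W$ is simply connected, van Kampen's theorem shows that $\mu$ normally generates $\pi_1W_1=\pi_1X_1$. The two halves of $X$ share $\mu$ and meet in a connected set, so $\mu$ normally generates $\pi_1X$.

We have $H_2(W,W_1)\cong H^2(N)\cong\ZZ$, and the map from $H_2(W)$ to this group is intersection with $S$. Hence $H_1(W_1)\cong\ZZ_n$. Also
$$
H_1(W_1,\partial W)\cong H^3(W_1,\partial N)\cong H^3(W,N)=0,
$$
because $H^2(W)\to H^2(N)$ is an isomorphism and $H^3(W)=0$. So $H_1(\partial W)\to H_1(W_1)$ is a surjection between groups of order $n$, and therefore an isomorphism. Since $H_1(E_K)$ is generated by $\mu$ and maps onto $H_1(X_1)$, the Mayer--Vietoris sequence shows that the folding map $H_1(X)\to H_1(X_1)$ is an isomorphism. This proves (b).

Let $X_0\subset X$ be the double of $W_1$ along $E_K$. It is the exterior of $\widehat S$ in the double of $W\setminus\operatorname{int}B$ along $\partial B$, which is $W\#(-W)$. The intersection form of $W\#(-W)$ is $\langle n\rangle\oplus\langle-n\rangle$, and $[\widehat S]$ is a nonzero class of square zero. Over $\RR$, its orthogonal complement is the line that it spans. Every class coming from $X_0$ lies in this complement, so the intersection form of $X_0$ vanishes. As $X$ is obtained from $X_0$ by attaching $3$-handles, $H_2(X_0)\to H_2(X)$ is onto. Thus $b^+(X)=0$.

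Finally, $e(W_1)=e(W)-e(N)=2g$ and $e(E_K)=0$. Hence $e(X)=2(2g-(k-1))$.
\end{proof}

This establishes Theorem 2. \qed

\end{document}
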